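\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\quand}{\quad\text{and}\quad}
\newcommand{\Leb}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\G}{\operatorname{G}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
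\def\cW{{\mathcal W}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\vep{\varepsilon}

\title[Pesin's formula for generic diffeomorphisms]{Pesin's formula for empirical measures of generic partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for a $C^r$ generic partially hyperbolic diffeomorphism, $2\le r\le\infty$, every Gibbs $u$-state is an SRB measure. Hence all Ces\`aro limits of Lebesgue almost every point satisfy Pesin's formula for the full entropy, whereas the criterion of Hua, Yang and Yang gives it for the partial entropy. Nothing is assumed about the center bundle. For $r=1$ we obtain the same conclusion away from homoclinic tangencies.

These results come from a theorem that needs no hyperbolicity: for a $C^r$ generic diffeomorphism, $r\ge2$, the entropy of every ergodic measure fills the unstable directions in order, from the weakest to the strongest. This also proves the Kaplan--Yorke formula for the hyperbolic SRB measures of such diffeomorphisms.
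\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed Riemannian manifold of dimension $d$. A diffeomorphism $f$ of $M$ is \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^{cs}\oplus E^u$, with $E^u\ne0$, such that for some $n\ge1$,
$$
\|Tf^n v^u\|\ge 2\quand \|Tf^n v^u\|\ge 2\|Tf^n v^{cs}\|
$$
for all unit vectors $v^u\in E^u$, $v^{cs}\in E^{cs}$ based at the same point. This includes the usual case $E^{cs}=E^s\oplus E^c$. The bundle $E^u$ is tangent to a foliation $\cF^u$, along which every invariant probability $\mu$ has a \emph{partial entropy} $h_\mu(f,\cF^u)$. We write
$$
\G^u(f)=\Big\{\mu:\ h_\mu(f,\cF^u)=\int\log|\det(Tf\mid_{E^u})|\,d\mu\Big\}.
$$
When $f$ is $C^2$, these measures are the \emph{Gibbs $u$-states} of Pesin and Sinai~\cite{PS82}.

The \emph{Ces\`aro limits} of a point $x$ are the accumulation points of $\frac1n\sum_{k=0}^{n-1}\delta_{f^k(x)}$. The \emph{basin} of $\mu$ is the set of points having $\mu$ as their only Ces\`aro limit, and $\mu$ is \emph{physical} when its basin has positive volume. The main theorem of Hua, Yang and Yang~\cite{HYY} says that if $f$ is $C^1$ and partially hyperbolic, then all Ces\`aro limits of Lebesgue almost every point lie in $\G^u(f)$. It was obtained independently by Crovisier, Yang and Zhang~\cite{CYZ}, who also treat attracting sets.

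This criterion only sees the expansion along $E^u$. One would like to have the full \emph{Pesin formula}
\begin{equation}\label{eq.pesin}
h_\mu(f)=\int\sum\lambda^+(x)\,d\mu(x),
\end{equation}
where the sum is over all positive Lyapunov exponents, with multiplicity. As in~\cite{CYZ}, we call $\mu$ an \emph{SRB measure} if it satisfies~\eqref{eq.pesin}. For $C^2$ diffeomorphisms this is equivalent to absolute continuity along the Pesin unstable manifolds~\cite{LY1}. Earlier results in this direction restrict the center:
\begin{itemize}
\item If $f$ is $C^{1+\alpha}$ and $\dim E^c=1$, the trichotomy in~\cite{HYY} shows that typical Ces\`aro limits are SRB; see also~\cite{CYZ}.
\item If $E^c$ is a dominated sum of line bundles, SRB measures exist~\cite{CMY}, and Burguet~\cite{Bu} proved that almost every point has some Ces\`aro limit with an SRB component.
\item For more general centers, SRB measures have been constructed under hypotheses on the center exponents~\cite{BV,ABV,CM,COSY}; see~\cite{BB} for $C^\infty$ maps without domination.
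\item Measure rigidity arguments show that Gibbs $u$-states are SRB, or have additional invariance, under non-integrability hypotheses or in particular families~\cite{Ka,ALOS,Ob,BEFR}.
\end{itemize}
Our first theorem removes every such restriction for generic diffeomorphisms. Throughout, $r$ is an integer or $\infty$.

\begin{main}\label{main.pesin}
Let $2\le r\le\infty$. There is a residual set $\cR^r\subset\Diff^r(M)$ such that for every partially hyperbolic $f\in\cR^r$, every measure in $\G^u(f)$ is an SRB measure. In particular, all Ces\`aro limits of Lebesgue almost every point satisfy~\eqref{eq.pesin}.
\end{main}

\begin{remark}
A well known example (compare~\cite{BB}) shows that genericity cannot be omitted. Let $g$ be the time-one map of a flow on $S^2$ whose non-wandering set consists of three hyperbolic sources and a hyperbolic saddle with two homoclinic loops. If $A$ is a sufficiently strong linear Anosov map of $\TT^2$, then $A\times g$ is partially hyperbolic. Its ergodic measures live on four tori. Each has a positive center exponent and entropy at most $h_{\rm top}(A)$. So $A\times g$ has no SRB measure at all.
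\end{remark}

Thus the necessary condition of~\cite{HYY} for a measure to be physical is, generically, also sufficient for \emph{hyperbolic} ergodic measures, that is, those without zero exponents.

\begin{maincor}\label{maincor.physical}
Let $f\in\cR^r$ be partially hyperbolic, $2\le r\le\infty$.
\begin{itemize}
\item[(i)] Every non-empty compact invariant set saturated by $\cF^u$ supports an ergodic SRB measure. In particular, $f$ has one.
\item[(ii)] A hyperbolic ergodic measure is physical if and only if it belongs to $\G^u(f)$.
\item[(iii)] If $f$ is also a transitive Anosov diffeomorphism, then $\G^u(f)$ is a single measure, whose basin has full volume in every leaf of $\cF^u$.
\end{itemize}
\end{maincor}

In (iii), $E^u$ may be any strong unstable sub-bundle. This uniqueness was conjectured in~\cite{GMK} near a linear map of $\TT^3$, and was studied in~\cite{ALOS}.

Theorem~\ref{main.pesin} is a special case of a result about all ergodic measures of a generic diffeomorphism. Let $\mu$ be ergodic, with distinct positive exponents $\lambda_1>\dots>\lambda_q$ of multiplicities $m_1,\dots,m_q$. Let $h_i$ be its partial entropy along the strong unstable manifolds that correspond to $\lambda_1,\dots,\lambda_i$ (Section~\ref{ss.entropy}). Ledrappier and Young~\cite{LY2} proved that $h_i\ge h_\mu(f)-\sum_{i<j\le q}m_j\lambda_j$. We show that $h_i$ is as small as this allows.

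\begin{main}\label{main.entropy}
Let $2\le r\le\infty$. There is a residual set $\cR^r\subset\Diff^r(M)$, invariant under $f\mapsto f^{-1}$, such that for every $f\in\cR^r$, every ergodic measure $\mu$ of $f$ and every $1\le i\le q$,
\begin{equation}\label{eq.filling}
h_i=\max\Big\{0,\ h_\mu(f)-\sum_{i<j\le q}m_j\lambda_j\Big\}.
\end{equation}
\end{main}

This is the set $\cR^r$ used in the other statements. Formula~\eqref{eq.filling} is also typical in a measure theoretic sense; see Remark~\ref{rk.prevalent}.

Kaplan and Yorke~\cite{KY,FKYY} conjectured that the dimension of the natural measure of a typical system is determined by its exponents. For surfaces this follows from the work of Young~\cite{Yo}. Ledrappier and Young~\cite{LY3} proved a version for random diffeomorphisms. To our knowledge, the deterministic problem has remained open in higher dimension. Applying Theorem~\ref{main.entropy} to $f^{-1}$ settles its generic form for hyperbolic measures.

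\begin{maincor}\label{maincor.KY}
Let $f\in\cR^r$, $2\le r\le\infty$, and let $\mu$ be a hyperbolic ergodic SRB measure with exponents $\hat\lambda_1\ge\dots\ge\hat\lambda_d$. Let $k\le d$ be the largest integer with $\hat\lambda_1+\dots+\hat\lambda_k\ge0$. Then the pointwise dimension of $\mu$ is almost everywhere equal to
$$
k+\frac{\hat\lambda_1+\dots+\hat\lambda_k}{|\hat\lambda_{k+1}|}\qquad(\text{to $d$, if $k=d$}).
$$
\end{maincor}

Finally we return to the $C^1$ setting of~\cite{HYY}. A diffeomorphism is \emph{away from tangencies} if it is not a $C^1$ limit of diffeomorphisms having a homoclinic tangency. This is the case when $E^c$ is one dimensional, or a dominated sum of line bundles.

\begin{main}\label{main.C1}
There is a residual set $\cR^1\subset\Diff^1(M)$ with the following property. Let $f\in\cR^1$ be partially hyperbolic, let $\mu\in\G^u(f)$ be ergodic, and let $E\oplus F$ be a dominated splitting over $\supp\mu$ such that the exponents of $\mu$ along the dominating bundle $F$ are positive. Then
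$$h_\mu(f)\ge\int\log|\det(Tf\mid_F)|\,d\mu.$$
If moreover $f$ is away from tangencies, then the conclusions of Theorem~\ref{main.pesin} hold for $f$.
\end{main}

We do not know whether Theorem~\ref{main.pesin} holds for $r=1$ with an arbitrary center. Nor do we prove that typical points have a single Ces\`aro limit, or that SRB measures with a zero exponent are physical. In particular, Palis' conjecture on the existence and finiteness of physical measures is not settled here.

The proof of Theorem~\ref{main.entropy} belongs to the transversality method of fractal geometry, see for instance~\cite{Fa}. B\'ar\'any, Simon and \'Spiewak~\cite{BSS} showed, for conformal iterated function systems, that this method can handle all ergodic measures simultaneously. The use of a large number of independent local perturbations is inspired by Tsujii's work on partially hyperbolic surface endomorphisms~\cite{Ts}. We code orbits by a partition of the kind introduced by Ma\~n\'e~\cite{Ma}.

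Section~\ref{s.preliminary} collects the tools. In Section~\ref{s.exceptional} we place all diffeomorphisms violating~\eqref{eq.filling} in countably many exceptional sets, and in Section~\ref{s.proof} we show that these are nowhere dense. Theorem~\ref{main.pesin} and the corollaries are deduced in Section~\ref{s.applications}, and Theorem~\ref{main.C1} in Section~\ref{s.C1}. Two lemmas of ergodic theory are proved in the Appendix.

\section{Preliminary}\label{s.preliminary}

\subsection{Partial entropy}\label{ss.entropy}
Let $f$ be $C^2$ and let $\mu$ be ergodic, with distinct exponents $\lambda_1>\dots>\lambda_p$, of which the first $q$ are positive. Denote by $E_j$ the Oseledets spaces and by $m_j$ their dimensions. For $i\le q$ and almost every $x$, the set
$$
W^i(x)=\Big\{y:\ \limsup_{k\to\infty}\tfrac1k\log\dist(f^{-k}x,f^{-k}y)\le-\lambda_i\Big\}
$$
is an immersed manifold tangent at $x$ to $E_1\oplus\dots\oplus E_i$. Let $d^i$ be its intrinsic distance. By the unstable manifold theorem~\cite{BP,LY2}, for almost every $x$ and every $\eta>0$ there is $C>0$ such that all $y\in W^i(x)$ with $d^i(x,y)$ small enough satisfy
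\begin{equation}\label{eq.leaf}
d^i(x,y)\le2\dist(x,y),\qquad
\dist(f^{-k}x,f^{-k}y)\le Ce^{-(\lambda_i-\eta/2)k}d^i(x,y)\quad(k\ge0).
\end{equation}
Let $\xi$ be an increasing measurable partition subordinate to $W^i$, with conditional measures $\mu^\xi_x$. The partial entropy is $h_i=H_\mu(\xi\mid f\xi)$. Put $h_0=0$ and
$$
V(x,n,s)=\{y\in W^i(x):\ d^i(f^kx,f^ky)<s\text{ for }0\le k<n\}.
$$

\begin{theorem}[Ledrappier--Young~\cite{LY2}]\label{t.LY}
For almost every $x$,
$$h_i=\lim_{s\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu^\xi_x(V(x,n,s)).$$
Moreover $h_q=h_\mu(f)$, the numbers $\gamma_j=(h_j-h_{j-1})/\lambda_j$ satisfy $0\le\gamma_j\le m_j$, and the dimension of $\mu$ along $W^q$ is $\gamma_1+\dots+\gamma_q$.
\end{theorem}

\subsection{Charts}
Fix $r_0\in(0,1/2)$ and finitely many normal coordinate charts $\theta_s:U_s\to B(0,4r_0)\subset\RR^d$ with the following properties: the compact sets $M_s=\theta_s^{-1}(\overline B(0,r_0))$ cover $M$, each $\theta_s$ is $2$-bi-Lipschitz, and the transition maps have bounded first and second derivatives.

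For an integer $L\ge1/r_0$, let $\cU_L$ be the interior in $\Diff^2(M)$ of the set of $g$ such that:
\begin{itemize}
\item $g$ and $g^{-1}$ are $L$-Lipschitz;
\item if $x\in M_s$ and $g(x)\in M_{s'}$, then $\theta_{s'}g\theta_s^{-1}$ is defined on $B(\theta_s(x),1/L)$, and its second derivative has norm at most $L$ there.
\end{itemize}
The open sets $\cU_L$ cover $\Diff^2(M)$.

\subsection{A linear estimate}
A \emph{spectrum} consists of positive integers $m_1,\dots,m_p$ with sum $d$, rational numbers $\chi_1>\dots>\chi_p$ and $\eta,\vep$, and integers $\Lambda,N$, such that distinct elements of $\{0,\chi_1,\dots,\chi_p\}$ are at least $8\eta$ apart and
$$
0<4\vep\le\eta\le1,\qquad \Lambda\ge1+\max_j|\chi_j|,\qquad N\eta\ge\Lambda.
$$
Given a spectrum, let $q$ be the number of positive $\chi_j$, and set
$$D=\frac{4e^\Lambda}{1-e^{-\vep}},\qquad\kappa=\frac1{4D}.$$
Split $\RR^d=\RR^{m_1}\oplus\dots\oplus\RR^{m_p}$ into orthogonal blocks, and write $v=v^{\le j}+v^{>j}$, where $v^{\le j}$ consists of the first $j$ blocks. A matrix is \emph{admissible} if it is block diagonal and the singular values of its $j$-th block lie in $[e^{\chi_j-\vep},e^{\chi_j+\vep}]$ for every $j$. We need the usual estimate for perturbations of an exponential dichotomy.

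\begin{lemma}\label{l.linear}
Let $|\sigma|\le\Lambda$, with $|\sigma-\chi_j|\ge2\vep$ for all $j$. Write $v=v^++v^-$, where $v^+$ consists of the blocks with $\chi_j>\sigma$. Suppose that
$$|v_{k+1}-A_kv_k|\le\kappa|v_k|+b_k\qquad(k_0\le k<k_1)$$
with $A_k$ admissible. Put $\alpha^-=e^{-\sigma k_0}|v^-_{k_0}|$, $\alpha^+=e^{-\sigma k_1}|v^+_{k_1}|$ and $b=\max_ke^{-\sigma k}b_k$. Then
\begin{itemize}
\item[(a)] $e^{-\sigma k}|v_k|\le2\alpha^-+2\alpha^++Db$ for $k_0\le k\le k_1$;
\item[(b)] $e^{-\sigma k_0}|v^+_{k_0}|\le\frac14\alpha^-+2\alpha^++Db$;
\item[(c)] $e^{-\sigma k_1}|v^-_{k_1}|\le2\alpha^-+\frac14\alpha^++Db$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\tilde v_k=e^{-\sigma k}v_k$ and $S=\max_k|\tilde v_k|$. Then $|\tilde v_{k+1}-e^{-\sigma}A_k\tilde v_k|\le e^\Lambda(\kappa S+b)$. The matrix $e^{-\sigma}A_k$ has norm at most $e^{-\vep}$ on the blocks of $v^-$, and so does its inverse on the blocks of $v^+$. Iterating forward from $k_0$ and backward from $k_1$, we get
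$$|\tilde v^\pm_k|\le\alpha^\pm+\tfrac D4(\kappa S+b)=\alpha^\pm+\tfrac1{16}S+\tfrac14Db.$$
Adding these two inequalities gives (a). Substituting (a) into them gives (b) and (c).
\end{proof}

\subsection{Words and recurrence}
For each $m\ge0$ fix a cover $\cA_m$ of $M$ by $O(e^{dm})$ closed sets of diameter at most $e^{-m}$. Our alphabet $\cA$ is the disjoint union of the $\cA_m$. We write $|w|=m$ for a letter $w\in\cA_m$.

The next lemma is a form of universal coding. What matters is that the lists $\cW_n(H)$ depend neither on the map nor on the measure.

\begin{lemma}\label{l.words}
For $H>0$ and $n\ge1$ there are sets $\cW_n(H)\subset\cA^{n+1}$, with $\#\cW_n(H)\le e^{Hn}$, having the following property. Let $f$ be a diffeomorphism, $\mu$ an ergodic measure with $h_\mu(f)<H$, and $w:M\to\cA$ a measurable map with $\int|w(x)|\,d\mu<\infty$. Then for almost every $x$ and all large $n$,
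$$\big(w(x),w(fx),\dots,w(f^nx)\big)\in\cW_n(H).$$
\end{lemma}

We also use a standard consequence of the return time theorem of Ornstein and Weiss~\cite{OW}.

\begin{lemma}\label{l.recurrence}
If $\mu$ is ergodic, $h_\mu(f)>0$ and $\vep>0$, then $\inf_{k\ne0}e^{\vep|k|}\dist(f^kx,x)>0$ for almost every $x$.
\end{lemma}

Both proofs are given in the Appendix.

\section{The exceptional sets}\label{s.exceptional}
We have no control on how ergodic measures vary with the diffeomorphism. So we express the failure of~\eqref{eq.filling} by closed conditions on finite pieces of orbits, in which no measure appears.

\subsection{Types and configurations}
\begin{definition}
A \emph{type} consists of a spectrum, an index $1\le i<q$, and:
\begin{itemize}
\item positive integers $K,R,\ell_*$ and $L\ge1/r_0$, and positive rationals $H,J$ and $\rho<1$;
\item a chart $\theta_*=\theta_{s_*}$ and a rational $d\times d$ matrix $C_*$ with $\|C_*\|\le1$, $\|C_*^{-1}\|\le\ell_*$;
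\item rational points $o_1,\dots,o_K\in\RR^d$ such that the balls $\overline B(o_a,4\rho)$ are pairwise disjoint and contained in $B(0,2r_0)$.
\end{itemize}
\end{definition}

There are countably many types. For a given type we put
$$
\delta=\frac\kappa{40L^2},\qquad\zeta=\frac{e^{-\eta R/2}}\rho,\qquad O=\bigcup_{a=1}^K\theta_*^{-1}(B(o_a,4\rho)).
$$
Lemma~\ref{l.comparison} below, which holds for every type, provides a constant $c_*$ depending only on the charts, $D$, $L$ and $\ell_*$. The type is \emph{good} if $12c_*\zeta\le1$ and
\begin{equation}\label{eq.good}
HN+d\Lambda+K\Big(H-J-\sum_{i<j\le q}m_j(\chi_j-2\vep)+(N+2)d\vep\Big)<0.
\end{equation}

Let $g\in\cU_L$, $x\in M$, and let $I\ni0$ be an interval of integers. A \emph{frame} along the orbit of $x$ is a sequence $(s_k,C_k,\ell_k)_{k\in I}$ of chart indices, matrices and numbers with the following two properties.
\begin{itemize}
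\item[(F1)] $g^k(x)\in M_{s_k}$, $\|C_k\|\le1$, $\|C_k^{-1}\|\le\ell_k$ and $e^{-\vep}\le\ell_{k+1}/\ell_k\le e^\vep$. Moreover $s_0=s_*$, $C_0=C_*$ and $\ell_0\le\ell_*$.
\item[(F2)] Let $\psi_k(v)=\theta_{s_k}^{-1}(\theta_{s_k}(g^kx)+C_kv)$ and $G_k=\psi_{k+1}^{-1}g\psi_k$. Then $\|TG_k(0)-A_k\|\le\kappa/2$ for some admissible $A_k$.
\end{itemize}
Note that $1\le\ell_k\le\ell_*e^{\vep|k|}$ and $G_k(0)=0$. The convex set
$$\Omega_k=\{v:\ |C_kv|\le10\delta/\ell_k\}$$
is contained in the unit ball. By the definition of $\cU_L$, the map $G_k$ is defined on $\Omega_k$, and there $\|TG_k(v)-TG_k(0)\|\le L\ell_{k+1}|C_kv|\le\kappa/2$. Thus
\begin{equation}\label{eq.chart}
\|TG_k-A_k\|\le\kappa\quand\|T^2G_k\|\le L\ell_{k+1}\qquad\text{on }\Omega_k.
\end{equation}

Fix $n\ge1$. A word $(w_k)_{k\in I}$ \emph{codes} $x$ on $I$ if $g^k(x)\in w_k$ for all $k\in I$, and there is a frame such that for every $k\in I$ one can find $j\in I$ with
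\begin{equation}\label{eq.code}
L^{|k-j|}\le e^{\vep n}\quand L^{|k-j|}\diam w_j\le\delta/\ell_k.
\end{equation}

\begin{definition}
Let $w^0\in\cW_{Nn}(H)$, with its letters indexed by $0,-1,\dots,-Nn$, and let $w^1,\dots,w^K\in\cW_n(H)$, with their letters indexed by $0,\dots,n$. Points $x_0,\dots,x_K$ form an \emph{$n$-configuration} of $g\in\cU_L$ with these words if:
\begin{itemize}
\item[(C1)] $w^0$ codes $x_0$ on $[-Nn,0]$, and $w^a$ codes $x_a$ on $[0,n]$ for $1\le a\le K$;
\item[(C2)] $\dist(g^kx_a,g^kx_0)\le(\delta/\ell_*)e^{-(\chi_i-\eta)|k|}$ for $-Nn\le k\le0$ and $1\le a\le K$;
\item[(C3)] $|\theta_*(x_a)-o_a|\le\rho$ for $1\le a\le K$;
\item[(C4)] $x_0\notin O$, and $g^k(x_a)\notin O$ for $0<|k|\le R$ and $0\le a\le K$.
\end{itemize}
Let $Z_n(g)$ be the number of tuples $(w^1,\dots,w^K)$ that occur in $n$-configurations of $g$. The \emph{exceptional sets} are the sets
$$\cB=\{g\in\cU_L:\ Z_n(g)\ge e^{KJn}\text{ for all }n\ge n_0\},$$
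one for each good type and each $n_0\ge1$.
\end{definition}

\begin{lemma}\label{l.closed}
Given the words and a closed set $P\subset M$, the set of $g$ having an $n$-configuration with these words and with $x_0\in P$ is closed in $\cU_L$. Every exceptional set is closed in $\cU_L$.
\end{lemma}
\begin{proof}
The points, the frames, the matrices $A_k$ and the indices $j$ in~\eqref{eq.code} range over compact sets, and all the conditions imposed on them are closed. This gives the first assertion. Since there are finitely many choices of words, $Z_n$ is upper semi-continuous, which gives the second.
\end{proof}

\subsection{Measures that violate the formula}
\begin{proposition}\label{p.belongs}
Suppose that $f\in\Diff^2(M)$ has an ergodic measure $\mu$ for which~\eqref{eq.filling} fails. Then $f$ belongs to an exceptional set.
\end{proposition}
\begin{proof}
By Theorem~\ref{t.LY}, failure means that for some $1\le i<q$,
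$$h_i>0\quand h_\mu(f)-h_i<\sum_{i<j\le q}m_j\lambda_j.$$

\noindent(1). The constants.

Take a rational $\eta\in(0,1]$ such that distinct elements of $\{0,\lambda_1,\dots,\lambda_p\}$ are at least $9\eta$ apart, and integers $\Lambda\ge2+\max|\lambda_j|$ and $N\ge\Lambda/\eta$. Next take rationals $0<\vep\le\eta/4$, $H>h_\mu(f)$ and $0<J<J'<h_i$, and rationals $\chi_j$ with $|\chi_j-\lambda_j|\le\vep/2$, where $\chi_j=0$ if $\lambda_j=0$. We choose $\vep$, $H-h_\mu(f)$ and $h_i-J$ so small that the coefficient of $K$ in~\eqref{eq.good} is negative. Then we fix $K$ so that~\eqref{eq.good} holds, and $L$ with $f\in\cU_L$.

\smallskip
\noindent(2). The frames.

Choose measurably $s(x)$ with $x\in M_{s(x)}$, and read $Tf$ in these charts. By the Oseledets--Pesin reduction theorem~\cite{BP}, there are measurable $C(x)$ and $\ell(x)$ such that, almost everywhere, $C(fx)^{-1}Tf(x)C(x)$ is admissible and
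$$\|C(x)\|\le\tfrac12,\qquad\|C(x)^{-1}\|\le\tfrac12\ell(x),\qquad e^{-\vep}\le\ell(fx)/\ell(x)\le e^\vep.$$
There are $s_*$, $\ell_*$, a rational matrix $C_*$ and a set $\Gamma$ of positive measure on which $s(x)=s_*$, $\ell(x)\le\ell_*$, and both $C(x)^{-1}C_*$ and its inverse are within $\kappa e^{-\Lambda}/2$ of the identity. Admissible matrices have norm at most $e^\Lambda$. Hence, for $x\in\Gamma$, the sequence $(s(f^kx),C(f^kx),\ell(f^kx))$ becomes a frame when $C(x)$ is replaced by $C_*$ at time $0$.

By~\eqref{eq.leaf} and Theorem~\ref{t.LY}, after shrinking $\Gamma$ there are $r_1>0$ and $n_1$ such that for every $x\in\Gamma$,
\begin{gather}
d^i(x,y)\le2\dist(x,y)\quad\text{if }y\in W^i(x),\ d^i(x,y)\le r_1,\label{eq.flat}\\
\mu^\xi_x(V(x,n,r_1))\le e^{-J'n}\quad\text{if }n\ge n_1.\label{eq.bowen}
\end{gather}

\noindent(3). The words.

For $x\in\Gamma$ let $n_\Gamma(x)$ be the sum of the first return times to $\Gamma$ under $f$ and under $f^{-1}$. Let $m(x)$ be the least integer with
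$$e^{-m(x)}\le\min\{\delta/\ell_*,\,r_1/4\}\,(2L)^{-n_\Gamma(x)}.$$
Outside $\Gamma$ put $m=n_\Gamma=0$. Both functions are integrable, by Kac's lemma. Choose measurably a letter $w(x)\in\cA_{m(x)}$ containing $x$.

For almost every $x\in\Gamma$ and all large $n$, Lemma~\ref{l.words}, applied to $f$ and $f^{-1}$, shows that the \emph{forward word} $(w(f^kx))_{0\le k\le n}$ is in $\cW_n(H)$ and the \emph{backward word} $(w(f^{-k}x))_{0\le k\le Nn}$ is in $\cW_{Nn}(H)$. These words code $x$. Indeed, given $k$, let $j$ be the time between $0$ and $k$, closest to $k$, at which $f^j(x)\in\Gamma$. Then $|k-j|<n_\Gamma(f^jx)$ and $\ell_k\le2^{|k-j|}\ell_*$, which gives the second inequality in~\eqref{eq.code}. The first holds for large $n$, because $\max_{|j|\le Nn}n_\Gamma(f^jx)=o(n)$ by the ergodic theorem.

Take $n_2\ge n_1$ and $\Gamma'\subset\Gamma$ of positive measure such that all this holds on $\Gamma'$ for every $n\ge n_2$. We may assume that~\eqref{eq.leaf} and the conclusion of Lemma~\ref{l.recurrence} hold on $\Gamma'$.

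\smallskip
\noindent(4). A piece of leaf.

Choose an element $\Xi$ of $\xi$ whose conditional measure $\nu$ satisfies $\nu(\Gamma')>0$. Choose $x_0\in\Gamma'\cap\Xi$ in the support of $\nu\mid_{\Gamma'}$ for the leaf topology. Let $X$ be the intersection of $\Gamma'\cap\Xi$ with a small $d^i$-ball around $x_0$. Then $\nu(X)>0$. By~\eqref{eq.leaf} we may assume that $X$ has $d^i$-diameter less than $r_1$, and that every point of $X$ satisfies the inequality in (C2) for all $k\le0$.

Suppose that $x,y\in X$ have the same forward word up to time $n$. If $0\le j\le n$, $f^j(x)\in\Gamma$ and $d^i(f^jx,f^jy)<r_1$, then~\eqref{eq.flat} gives
$$d^i(f^jx,f^jy)\le2\diam w(f^jx)\le\tfrac12r_1L^{-n_\Gamma(f^jx)}.$$
So the leaf distance stays below $r_1$ up to and including the next visit of $x$ to $\Gamma$. By induction, starting at $j=0$, we get $y\in V(x,n,r_1)$. By~\eqref{eq.bowen},
\begin{equation}\label{eq.smallwords}
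\nu\{y\in X:\ y\text{ has a given forward word up to time }n\}\le e^{-J'n}\qquad(n\ge n_1).
\end{equation}
Similarly, let $B\subset M$ be a ball of radius $s$ and $x\in X\cap B$. By~\eqref{eq.flat}, $X\cap B\subset V(x,n,r_1)$ as long as $4sL^n<r_1$. So there is $C>0$ such that for all such balls,
\begin{equation}\label{eq.frostman}
\nu(X\cap B)\le Cs^{J'/\log L}.
\end{equation}

\noindent(5). The configurations.

Pick $x_1,\dots,x_K$ independently according to the normalization of $\nu\mid_X$. Almost surely they lie in its support, and there is $c_0>0$ such that
\begin{equation}\label{eq.slow}
\dist(f^kx_a,x_b)\ge c_0e^{-\vep|k|}
\end{equation}
for all $0\le a\le K$, $1\le b\le K$ and $k\in\mathbb Z$ with $(a,k)\ne(b,0)$. For $a=b$ this is Lemma~\ref{l.recurrence}. For $a\ne b$, fix $x_a$. By~\eqref{eq.frostman}, the probability that $x_b$ violates~\eqref{eq.slow} for some $k$ tends to zero with $c_0$. Fix such points and such a $c_0$.

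Take $R$ large, a rational $\rho$ between $c_0e^{-\vep R}/40$ and $c_0e^{-\vep R}/20$, and rational points $o_a$ within $\rho/2$ of $\theta_*(x_a)$. The set $\theta_*^{-1}(\overline B(o_a,4\rho))$ lies within distance $9\rho<c_0e^{-\vep R}/2$ of $x_a$. By~\eqref{eq.slow}, these sets are disjoint, and the points listed in (C4) lie outside $\overline O$. Moreover $\zeta\le40c_0^{-1}e^{-\eta R/4}$, while $c_*$ does not depend on $R$, $\rho$ or the $o_a$. For large $R$ we have therefore defined a good type.

Conditions (C3) and (C4) persist when each $x_a$, $a\ge1$, moves in a small neighborhood $X_a$ of $x_a$ in $X$, and $\nu(X_a)>0$. So for $n\ge n_2$, every element of $\{x_0\}\times X_1\times\dots\times X_K$ is an $n$-configuration. By~\eqref{eq.smallwords},
$$Z_n(f)\ge\prod_{a=1}^K\big(\nu(X_a)e^{J'n}\big),$$
which exceeds $e^{KJn}$ for all large $n$.
\end{proof}

\section{Proof of Theorem~\ref{main.entropy}}\label{s.proof}
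The idea is as follows. Write $S=\sum_{i<j\le q}m_j\chi_j$. We push the leaf through $x_0$ in the weak unstable directions, independently at $K$ places. The probability that it then realizes a prescribed $K$-tuple of words is at most about $e^{-KSn}$. There are at most $e^{KHn}$ tuples, so one expects no more than $e^{K(H-S)n}$ of them to occur. A map in an exceptional set realizes $e^{KJn}$, which is far more. We must also sum over all possible leaves. This costs a factor $e^{(HN+d\Lambda)n}$, which is independent of $K$ and is absorbed when $K$ is large.

Fix a type. Let $W=\bigoplus_{i<j\le q}\RR^{m_j}\subset\RR^d$ and
$$\Pi=\{t=(t_1,\dots,t_K)\in W^K:\ \|t\|<\rho/2\},\qquad\|t\|=\max_a|t_a|.$$
Take smooth functions $\beta_a:\RR^d\to[0,1]$ with compact support in $B(o_a,4\rho)$, equal to $1$ on $B(o_a,2\rho)$, and with $|\nabla\beta_a|\le1/\rho$. For $t\in\Pi$, define $\varphi_t$ to be the identity outside $O$, and
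$$y\mapsto y+\sum_a\beta_a(y)C_*t_a$$
in the chart $\theta_*$. The derivative of this map is within $1/2$ of the identity. Hence $\varphi_t$ is a smooth family of $C^\infty$ diffeomorphisms, and $\varphi_0=\id$.

\begin{theorem}\label{t.null}
Let $\cB$ be an exceptional set and $\varphi_t$ the family associated with its type. For every $g_0\in\Diff^2(M)$, the set $\{t\in\Pi:\ \varphi_t\circ g_0\in\cB\}$ has zero Lebesgue measure.
\end{theorem}

Write $g_t=\varphi_t\circ g_0$. For each $n$, cover $\Pi$ by $O(e^{(N+2)dK\vep n})$ closed cubes $Q$ of diameter at most $e^{-(N+2)\vep n}$. Given such a cube, a letter $P\in\cA_{\Lambda n}$ and words $\mathbf w=(w^0,\dots,w^K)$, let $\Pi(\mathbf w,P,Q)$ be the set of $t\in\Pi\cap Q$ such that $g_t\in\cU_L$ and $g_t$ has an $n$-configuration with words $\mathbf w$ and with $x_0\in P$. By Lemma~\ref{l.closed} this set is $\sigma$-compact. The main estimate, proved in Section~\ref{ss.comparison}, compares two of its elements.

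\begin{lemma}\label{l.comparison}
There is $c_*$, depending only on the charts, $D$, $L$ and $\ell_*$, such that the following holds for all large $n$. Let $t,t'\in\Pi(\mathbf w,P,Q)$, $\tau=\|t'-t\|$ and $1\le a\le K$. Then there is $v\in\RR^d$ such that
\begin{align}
|v^{\le j}|&\le\tfrac14|v|+c_*\big(e^{-(\chi_j-2\vep)n}+\zeta\tau\big)\qquad(i<j\le q),\label{eq.future}\\
|v^{>i}-(t'_a-t_a)|&\le\tfrac14|v|+c_*\big(e^{-\Lambda n}+\zeta\tau\big).\label{eq.past}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t.null}]
Let $i<j\le q$, and suppose that $t,t'\in\Pi(\mathbf w,P,Q)$ satisfy $(t'_a-t_a)^{>j}=0$ for every $a$. Choose $a$ with $|t'_a-t_a|=\tau$, take $v$ from Lemma~\ref{l.comparison}, and put $e_j=e^{-(\chi_j-2\vep)n}+\zeta\tau$. By~\eqref{eq.future} and~\eqref{eq.past}, both $|v^{\le j}|$ and $|v^{>j}|$ are at most $\frac14|v|+c_*e_j$. Hence $|v|\le4c_*e_j$, and then~\eqref{eq.past} gives $\tau\le6c_*e_j$. Since $12c_*\zeta\le1$, we conclude that
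\begin{equation}\label{eq.fiber}
\tau\le12c_*e^{-(\chi_j-2\vep)n}.
\end{equation}

Let $\Pi_j$ be the projection of $\Pi(\mathbf w,P,Q)$ that keeps the blocks $j,\dots,q$ of each $t_a$. It is $\sigma$-compact, $\Pi_{i+1}$ is the whole set, and $\Pi_{q+1}$ is at most a point. The fibers of $\Pi_j\to\Pi_{j+1}$ lie in a space of dimension $Km_j$, and~\eqref{eq.fiber} bounds their diameter. Applying Fubini's theorem for $j=i+1,\dots,q$, we get
$$\Leb(\Pi(\mathbf w,P,Q))\le C\exp\Big(-Kn\sum_{i<j\le q}m_j(\chi_j-2\vep)\Big),$$
where $C$ denotes constants that depend only on the type. The number of triples $(\mathbf w,P,Q)$ is at most
$$C\exp\big(n(HN+KH+d\Lambda+(N+2)dK\vep)\big).$$
If $g_t\in\cB$ and $n\ge n_0$, then $t$ belongs to $\Pi(\mathbf w,P,Q)$ for at least $e^{KJn}$ triples. So the measure of $\{t:g_t\in\cB\}$ is at most $e^{-KJn}$ times the product of the last two bounds. By~\eqref{eq.good}, this tends to zero as $n\to\infty$.
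\end{proof}

\subsection{Proof of Lemma~\ref{l.comparison}}\label{ss.comparison}
\begin{proof}
Here $c$ denotes constants that depend only on the charts, $D$, $L$ and $\ell_*$. Put $g=g_t$ and $g'=g_{t'}$. Let $(x_b)$ and $(x'_b)$ be configurations of $g$ and $g'$ with words $\mathbf w$ and with $x_0,x'_0\in P$. Write $x_{b,k}=g^k(x_b)$ and $x'_{b,k}=(g')^k(x'_b)$. We only use the frames given by (C1) for $g$. We will prove the lemma with
$$v=C_*^{-1}\big(\theta_*(x'_a)-\theta_*(x_a)\big).$$

\noindent(1). The two maps in the same frames.

We have $g'=\varphi\circ g$, where $\varphi=\varphi_{t'}\varphi_t^{-1}$ is the identity outside $O$. In the chart $\theta_*$,
\begin{equation}\label{eq.varphi}
\varphi(y)-y=\sum_b\beta_b(\varphi_t^{-1}y)\,C_*(t'_b-t_b).
\end{equation}
This function is bounded by $\tau$, and its derivative by $2\tau/\rho$. So $\varphi$ moves points of $M$ by at most $2\tau$. Since the transition maps are bounded in $C^2$, the derivative of $\varphi-\id$ is at most $c\tau/\rho$ in every chart.

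In particular $(x'_{b,k})_k$ is a $2\tau$-pseudo-orbit of $g$. Let $k$ be in the interval on which $w^b$ codes $x_b$, and let $j$ be given by~\eqref{eq.code}. Both $x_{b,j}$ and $x'_{b,j}$ lie in $w^b_j$, and $\tau\le e^{-(N+2)\vep n}$. Therefore
\begin{equation}\label{eq.close}
\begin{aligned}
\dist(x_{b,k},x'_{b,k})&\le L^{|k-j|}(\diam w^b_j+2Nn\tau)\\
&\le\delta/\ell_k+2Nne^{-(N+1)\vep n}\le2\delta/\ell_k
\end{aligned}
\end{equation}
for large $n$, because $\ell_k\le\ell_*e^{N\vep n}$.

In each of the frames, write $\psi_{k+1}^{-1}g'\psi_k=G_k+\Phi_k$. For large $n$ this is defined on $\Omega_k$, where
\begin{equation}\label{eq.forcing}
|\Phi_k|\le ce^{\vep|k|}\tau,\qquad\|T\Phi_k\|\le ce^{\vep|k|}\tau/\rho,\qquad\Phi_k(y)=0\ \text{ if }g'(\psi_ky)\notin O.
\end{equation}

\noindent(2). The future of $x_a$.

In the frame of $x_a$, let $v_k=\psi_k^{-1}(x'_{a,k})$ for $0\le k\le n$. Then $v_0=v$, and $v_k\in\Omega_k$ by~\eqref{eq.close}. By~\eqref{eq.chart},
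$$|v_{k+1}-A_kv_k|\le\kappa|v_k|+|\Phi_k(v_k)|,$$
and the last term vanishes for $k<R$, by (C4) for $g'$. Apply Lemma~\ref{l.linear} with $\sigma=\chi_j-2\vep\ge7\eta$. We have $v^+=v^{\le j}$, $\alpha^-\le|v|$, $\alpha^+\le e^{-\sigma n}$ and $b\le c\tau e^{(\vep-\sigma)R}\le c\zeta\tau$. Part (b) of that lemma gives~\eqref{eq.future}.

\smallskip
\noindent(3). The past of $x_0$.

From now on we use the frame of $x_0$, and $-Nn\le k\le0$. Put $e_*=e^{-\Lambda n}+\zeta\tau$ and $z_k=\psi_k^{-1}(x'_{0,k})$. As before,
$$|z_{k+1}-A_kz_k|\le\kappa|z_k|+|\Phi_k(z_k)|,$$
and by (C4) the last term vanishes for $-R-1\le k\le-1$. Apply Lemma~\ref{l.linear} with $\sigma=-\eta$. We have $\alpha^-\le e^{-\eta Nn}\le e^{-\Lambda n}$. Since $x_0,x'_0\in P$, we have $\alpha^+\le|z_0|\le2\ell_*e^{-\Lambda n}$. Finally $b\le c\tau e^{(\vep-\eta)R}\le c\zeta\tau$. Part (a) gives
\begin{equation}\label{eq.z}
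|z_k|\le ce_*e^{\eta|k|}.
\end{equation}

\noindent(4). The displacement of the leaf.

Let $y_k=\psi_k^{-1}(x_{a,k})$ and $y'_k=\psi_k^{-1}(x'_{a,k})$. By (C2) for both configurations, and since $\ell_k\le\ell_*e^{\eta|k|}$,
$$|C_ky_k|,\ |C_k(y'_k-z_k)|\le(2\delta/\ell_k)\,e^{-(\chi_i-2\eta)|k|}.$$
Also $|C_kz_k|\le4\delta/\ell_k$, by~\eqref{eq.close}. So $\Omega_k$ contains $y'_k$ and the parallelogram spanned by $y_k$ and $z_k$, and
\begin{equation}\label{eq.y}
|y_k|,\ |y'_k-z_k|\le e^{-(\chi_i-2\eta)|k|}.
\end{equation}
Consider the second difference $\omega_k=y'_k-y_k-z_k$. For $k\le-1$,
\begin{align*}
\omega_{k+1}={}&\big[G_k(y'_k)-G_k(y_k+z_k)\big]+\big[G_k(y_k+z_k)-G_k(y_k)-G_k(z_k)\big]\\
&+\big[\Phi_k(y'_k)-\Phi_k(z_k)\big].
\end{align*}
By~\eqref{eq.chart}, the first bracket is within $\kappa|\omega_k|$ of $A_k\omega_k$. By~\eqref{eq.chart}, \eqref{eq.z} and~\eqref{eq.y}, the second has norm at most
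$$L\ell_{k+1}|y_k||z_k|\le ce_*e^{-(\chi_i-4\eta)|k|}.$$
For the third bracket there are three cases.
\begin{itemize}
\item If $k=-1$, it equals $t'_a-t_a$. Indeed $\Phi_{-1}(z_{-1})=0$. By (C3) and $\|t'\|<\rho/2$, the point $\theta_*(\varphi_{t'}^{-1}x'_a)$ lies in $B(o_a,2\rho)$, where $\beta_a=1$. So~\eqref{eq.varphi} and $C_0=C_*$ give $\Phi_{-1}(y'_{-1})=t'_a-t_a$.
\item If $-R-1\le k\le-2$, it vanishes by (C4).
\item If $k<-R-1$, then by~\eqref{eq.forcing} and~\eqref{eq.y} its norm is at most
$$c(\tau/\rho)\,e^{-(\chi_i-2\eta-\vep)|k|}\le c\zeta\tau\, e^{-(\chi_i-4\eta)|k|}.$$
\end{itemize}
We can thus apply Lemma~\ref{l.linear}, with $\sigma=\chi_i-4\eta$, to the sequence
$$\omega_{-Nn},\ \dots,\ \omega_{-1},\ \omega_0-(t'_a-t_a).$$
The blocks with $\chi_j>\sigma$ are the first $i$, and $(t'_a-t_a)^{\le i}=0$. Hence $\alpha^+=|\omega_0^{\le i}|$. Moreover $b\le ce_*$, and $\alpha^-\le2e^{-2\eta Nn}\le2e_*$ by~\eqref{eq.y}. Part (c) gives
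$$|\omega_0^{>i}-(t'_a-t_a)|\le\tfrac14|\omega_0|+ce_*.$$
Finally $\omega_0=v-z_0$ and $|z_0|\le ce_*$, so~\eqref{eq.past} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main.entropy}}
\begin{proof}
Let $\cB$ be an exceptional set. By Lemma~\ref{l.closed}, $\cB\cap\Diff^r(M)$ is closed in the open set $\cU_L\cap\Diff^r(M)$. It has empty interior by Theorem~\ref{t.null}, because $\varphi_t\circ g_0\to g_0$ in the $C^r$ topology as $t\to0$, for every $g_0\in\Diff^r(M)$. So it is nowhere dense.

Let $\cR^r$ be the set of $f\in\Diff^r(M)$ such that neither $f$ nor $f^{-1}$ belongs to an exceptional set. There are countably many exceptional sets, and inversion is a homeomorphism of $\Diff^r(M)$. Thus $\cR^r$ is residual. By Proposition~\ref{p.belongs}, every $f\in\cR^r$ satisfies~\eqref{eq.filling}.
\end{proof}

\begin{remark}\label{rk.prevalent}
The family $\varphi_t$ in Theorem~\ref{t.null} does not depend on $g_0$. So the set where~\eqref{eq.filling} fails is covered by countably many sets, each of which is null along every translate $\varphi_t\circ g_0$ of one finite dimensional family. This is the analogue, for composition, of prevalence in the sense of~\cite{HSY}.
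\end{remark}

\section{Gibbs $u$-states and dimension}\label{s.applications}
We use the following properties of $\G^u$; see~\cite[Sections 3 and 4]{HYY} and~\cite{CYZ}.

\begin{proposition}\label{p.Gu}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism.
\begin{itemize}
\item[(1)] $\G^u(f)$ is compact and varies upper semi-continuously with $f$ in the $C^1$ topology. Almost every ergodic component of a measure in $\G^u(f)$ is in $\G^u(f)$.
\item[(2)] For Lebesgue almost every point of $M$, and for Lebesgue almost every point of any leaf of $\cF^u$, all Ces\`aro limits belong to $\G^u(f)$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main.pesin}]
Let $f\in\cR^r$ and let $\mu\in\G^u(f)$ be ergodic. By domination, $E^u=E_1\oplus\dots\oplus E_i$ almost everywhere for some $1\le i\le q$. Then $W^i(x)=\cF^u(x)$ almost everywhere, and
$$h_i=h_\mu(f,\cF^u)=\sum_{j\le i}m_j\lambda_j>0.$$
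By~\eqref{eq.filling}, $h_\mu(f)=\sum_{j\le q}m_j\lambda_j$, so $\mu$ is SRB. For a general $\mu\in\G^u(f)$, use Proposition~\ref{p.Gu}(1) and integrate over the ergodic decomposition. The assertion on Ces\`aro limits follows from Proposition~\ref{p.Gu}(2).
\end{proof}

\begin{remark}
The set $\cR^r$ was defined without reference to a splitting. Using~\cite[Theorem C]{CYZ} in place of Proposition~\ref{p.Gu}(2), the same proof applies to almost every point in the basin of any attracting set of $f\in\cR^r$ that has a splitting $E^{cs}\oplus E^u$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{maincor.physical}]
(i) Apply Proposition~\ref{p.Gu}(2) to a leaf contained in the set, and take a typical ergodic component of a Ces\`aro limit. It is SRB by Theorem~\ref{main.pesin}.

(ii) Physical measures belong to $\G^u(f)$ by Proposition~\ref{p.Gu}(2). Conversely, a hyperbolic ergodic measure in $\G^u(f)$ is SRB by Theorem~\ref{main.pesin}, and hyperbolic ergodic SRB measures of $C^2$ diffeomorphisms are physical~\cite{PuS}.

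(iii) A transitive $C^2$ Anosov diffeomorphism has exactly one SRB measure~\cite{Bo}. Now use Theorem~\ref{main.pesin} and Proposition~\ref{p.Gu}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor.KY}]
By Barreira, Pesin and Schmeling~\cite{BPS}, the pointwise dimension of $\mu$ exists almost everywhere and is the sum of its dimensions along the unstable and the stable manifolds. Let $u$ be the number of positive $\hat\lambda_j$. Since $\mu$ is SRB, $h_\mu(f)=\hat\lambda_1+\dots+\hat\lambda_u$, and the unstable dimension is $u$ by Theorem~\ref{t.LY}.

Now let $\lambda_j$, $m_j$, $\gamma_j$ refer to the positive exponents of $f^{-1}\in\cR^r$. Then $\sum\gamma_j\lambda_j=h_\mu(f)$. If $\gamma_i>0$, then $h_i>0$, and~\eqref{eq.filling} forces $\gamma_j=m_j$ for all $j>i$. So the stable dimension $\sum\gamma_j$ equals $l+s$, where the integer $l$ and $s\in[0,1)$ are determined by
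$$|\hat\lambda_{u+1}|+\dots+|\hat\lambda_{u+l}|+s|\hat\lambda_{u+l+1}|=\hat\lambda_1+\dots+\hat\lambda_u$$
(with $s=0$ if $u+l=d$). Thus $u+l=k$, and the formula follows.
\end{proof}

\section{$C^1$ generic diffeomorphisms}\label{s.C1}
We obtain Theorem~\ref{main.C1} by approximation. For this we need an entropy bound at a fixed scale, which comes from a volume argument in the spirit of~\cite{Ma,CCE}.

Let $E\oplus F$ be a dominated splitting over a compact invariant set of $f\in\Diff^1(M)$, and let $l=\dim F$. We recall some standard consequences of domination (see~\cite[Appendix B]{BDV}). Take a small compact neighborhood $Z$ of this set and a small $C^1$ neighborhood $\cV$ of $f$. For $g\in\cV$, the maximal invariant set $Z_g$ in $Z$ has a dominated splitting $E_g\oplus F_g$, depending continuously on $g$ and on the point. There are a cone field $\cC$ around $F$ and an integer $n_*$ such that $Tg^{n_*}$ maps $\cC$ into a fixed narrower cone field over $Z_g$.

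For $\delta_0>0$, call $Y\subset Z_g$ \emph{flat} if $\diam Y\le\delta_0$ and $\exp_x^{-1}(y)\in\cC(x)$ for all $x,y\in Y$. By the uniform continuity of $Tf$, we can take $\cV$ and $\delta_0$ so small that for all $g\in\cV$:
\begin{itemize}
\item if $Y$ is flat and $\diam g^{n_*}(Y)\le\delta_0$, then $g^{n_*}(Y)$ is flat;
\item flat sets are uniformly Lipschitz graphs over subsets of an $l$-dimensional ball, so their $l$-dimensional Hausdorff measure is bounded by a constant $C_1$.
\end{itemize}

\begin{lemma}\label{l.scale}
Let $g\in\cV$ be $C^2$, and let $\nu$ be an ergodic SRB measure on $Z_g$ whose exponents along $F_g$ are positive. Then every finite partition $\cP$ of diameter at most $\delta_0$ satisfies
$$h_\nu(g,\cP)\ge\lambda_F:=\int\log|\det(Tg\mid_{F_g})|\,d\nu.$$
\end{lemma}
\begin{proof}
Let $Y_0\subset Z_g$ be the full measure set on which the Shannon--McMillan--Breiman theorem holds for $\cP$ and the ergodic theorem holds for $\log|\det(Tg\mid_{F_g})|$. By~\cite{LY1}, almost every $x$ is a Lebesgue density point of $Y_0$ in its unstable manifold, whose tangent space at $x$ contains $F_g(x)$. Foliate a small neighborhood of $x$ in this manifold smoothly by $l$-disks almost parallel to $F_g(x)$. By Fubini's theorem, one of these disks $I$ has $\Leb_I(Y_0)>0$. It is tangent to $\cC$, and $I\cap Z_g$ is flat.

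For $y\in I\cap Y_0$, the angle between $Tg^n(T_yI)$ and $F_g(g^ny)$ tends to zero, so $\frac1n\log|\det(Tg^n\mid_{T_yI})|\to\lambda_F$. Given $\vep>0$, there is thus $Y\subset I\cap Y_0$ with $\Leb_I(Y)>0$ such that, for all large $n$, this determinant is at least $e^{n(\lambda_F-\vep)}$ on $Y$, and $Y$ meets at most $e^{n(h_\nu(g,\cP)+\vep)}$ elements $A$ of $\bigvee_{k=0}^ng^{-k}\cP$. If $n$ is a multiple of $n_*$, each $g^n(Y\cap A)$ is flat, by induction. The change of variables formula gives $\Leb_I(Y\cap A)\le C_1e^{-n(\lambda_F-\vep)}$. Summing over $A$ and letting $n\to\infty$, we get $h_\nu(g,\cP)\ge\lambda_F-2\vep$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.C1}]
Let $Z$ range over the finite unions of closed balls from a countable basis of $M$, and let $U$ range over the closures of the elements of a countable basis of the space of probabilities. Fix the dimension of $E^u$. By Proposition~\ref{p.Gu}(1), the set
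$$\{g:\ \text{there is }\nu\in\G^u(g)\cap U\text{ with }\nu(Z)=1\}$$
is closed in the corresponding open set of partially hyperbolic diffeomorphisms. Its relative boundary is therefore nowhere dense. Let $\cR^1$ be the complement of the union of all these boundaries.

Let $f$, $\mu$ and $E\oplus F$ be as in the statement. Take $Z$, $\cV$ and $\delta_0$ as above for the set $\supp\mu$, with $Z$ in our countable family. Since $\cR^\infty$ is dense in $\Diff^1(M)$, there are $f_n\in\cR^\infty\cap\cV$ converging to $f$. Since $f\in\cR^1$, there are $\mu_n\in\G^u(f_n)$ with $\mu_n(Z)=1$ and $\mu_n\to\mu$.

Any limit of the ergodic decompositions of the $\mu_n$ is a distribution on $f$-invariant measures with barycenter $\mu$, hence is the Dirac mass at $\mu$. So, by Proposition~\ref{p.Gu}(1), we may take the $\mu_n$ ergodic. They are SRB by Theorem~\ref{main.pesin}. For some $m$ we have $\int\log\|(Tf^m\mid_F)^{-1}\|\,d\mu<0$. The same then holds for $(f_n,\mu_n)$ when $n$ is large, so the exponents of $\mu_n$ along $F_{f_n}$ are positive.

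Take a finite partition $\cP$ of diameter at most $\delta_0$ with $\mu(\partial\cP)=0$. The entropy with respect to $\cP$ is upper semi-continuous at $(f,\mu)$, so Lemma~\ref{l.scale} gives
$$h_\mu(f)\ge h_\mu(f,\cP)\ge\limsup_nh_{\mu_n}(f_n,\cP)\ge\int\log|\det(Tf\mid_F)|\,d\mu.$$

Finally, suppose that $f$ is away from tangencies. By~\cite[Proposition 3.4]{LVY}, the support of every ergodic measure has a dominated splitting $E^1\oplus E^2\oplus E^3$ with $\dim E^2\le1$, negative exponents along $E^1$ and positive exponents along $E^3$. One of $E^3$ and $E^2\oplus E^3$ carries exactly the positive exponents. Taking it as $F$ and using Ruelle's inequality, we see that every ergodic $\mu\in\G^u(f)$ is SRB. We conclude by Proposition~\ref{p.Gu}, as in the proof of Theorem~\ref{main.pesin}.
\end{proof}

\appendix
\section{Proofs of Lemmas~\ref{l.words} and~\ref{l.recurrence}}
\begin{proof}[Proof of Lemma~\ref{l.words}]
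We use the classical device of mixing countably many Markov approximations. Since $\#\cA_m=O(e^{dm})$, there is a probability $\pi$ on $\cA$ with $\pi(w)$ proportional to $e^{-(d+1)|w|}$. Consider the kernels
$$P(\omega,w)=(1-s)P_0(\omega,w)+s\,\pi(w),\qquad\omega\in\cA^l,\ w\in\cA,$$
where $l\ge1$, $s\in(0,1)$ is rational, and $P_0\ge0$ is finitely supported, takes rational values, and satisfies $\sum_wP_0(\omega,w)\le1$. Each kernel defines weights
$$Q^P_n(w_0,\dots,w_n)=\prod_{k<l,\ k\le n}\pi(w_k)\prod_{l\le k\le n}P\big((w_{k-l},\dots,w_{k-1}),w_k\big)$$
of total mass at most one. Enumerate the kernels as $P^1,P^2,\dots$ and put
$$\cW_n(H)=\Big\{\mathbf w\in\cA^{n+1}:\ \sum_j2^{-j}Q^{P^j}_n(\mathbf w)\ge e^{-Hn}\Big\}.$$
Clearly $\#\cW_n(H)\le e^{Hn}$.

Given $f$, $\mu$ and $w$, consider the ergodic process $w_k=w\circ f^k$. The function $-\log\pi(w_0)$ is integrable, so $w_0$ has finite entropy. Hence $H_\mu(w_l\mid w_0,\dots,w_{l-1})$ converges, as $l\to\infty$, to a limit which is at most $h_\mu(f)$. Fix $l$ and $s$ with
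$$H_\mu(w_l\mid w_0,\dots,w_{l-1})-\log(1-s)<H.$$
Let $P_0$ converge pointwise to the conditional distribution of $w_l$ given $w_0,\dots,w_{l-1}$. Since $0\le-\log P(\omega,w)\le-\log(s\pi(w))$, dominated convergence provides a kernel with
$$\int-\log P\big((w_0,\dots,w_{l-1}),w_l\big)\,d\mu<H.$$
By the ergodic theorem, $-\frac1n\log Q^P_n(w_0,\dots,w_n)$ converges almost everywhere to this integral, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.recurrence}]
Let $L\ge2$ be a Lipschitz constant for $f^{\pm1}$. We may assume $\vep<\log L$. Take a partition $\cP$ with $h_\mu(f,\cP)>0$ generated by finitely many small balls. We can choose each radius to be a point of differentiability of the monotone function $s\mapsto\mu(B(o,s))$, where $o$ is the center. Then the $s$-neighborhood of the union $\Sigma$ of the boundary spheres has measure $O(s)$. By the Borel--Cantelli lemma, for almost every $x$ there is $c(x)>0$ such that
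$$\dist(f^mx,\Sigma)\ge c(x)(1+m)^{-2}\qquad(m\ge0).$$

Suppose that $\dist(f^kx,x)\le e^{-\vep k}$ with $k$ large, and let $n=\lfloor\vep k/(2\log L)\rfloor\le k$. Then $\dist(f^{m+k}x,f^mx)\le e^{-\vep k/2}$ for $0\le m<n$. So $f^k(x)$ and $x$ lie in the same element of $\bigvee_{m=0}^{n-1}f^{-m}\cP$, with $k=O(n)$. By~\cite{OW}, for almost every $x$ the return time to this element is $e^{n(h_\mu(f,\cP)+o(1))}$. Hence there are only finitely many such $k$. The same argument applies to $f^{-1}$, and almost every point is non-periodic.
\end{proof}

\end{document}
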